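\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{Equitable coloring beyond the Chen-Lih-Wu conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A proper $k$-coloring is equitable if its class sizes differ by at most one. The Chen-Lih-Wu conjecture predicts which graphs of maximum degree $k$ have no such coloring. For all large $k$, we determine the minimal graphs without an equitable $k$-coloring even when the maximum degree exceeds $k$ by a linear amount. A $k$-obstruction is a complete multipartite graph with odd part sizes $n_1,\dots,n_t$, where $t\ge2$ and $\sum_i\lceil n_i/2\rceil=k+1$. We prove that there is an absolute constant $\eps>0$ such that, for large $k$, every graph of maximum degree at most $(1+\eps)k$ that contains no $k$-obstruction has an equitable $k$-coloring. The number of vertices is arbitrary. This gives an equitable version of the Borodin-Kostochka conjecture for large degrees, and a sharp equitable version of Reed's $\omega,\Delta,\chi$ bound in the whole range $k\le\Delta\le(1+\eps)k$. The endpoint $\Delta=k$ is the Chen-Lih-Wu conjecture for large $k$.
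\end{abstract}

\section{Introduction}

Write $\chi(G)$, $\Delta(G)$ and $\omega(G)$ for the chromatic number, maximum degree and clique number of a graph $G$. The greedy algorithm colors $G$ with $\Delta(G)+1$ colors, and Brooks' theorem says when one color can be saved. Further colors can be saved if large cliques are absent. Borodin and Kostochka \cite{BK} conjectured that $\chi(G)<\Delta(G)$ whenever $\Delta(G)\ge 9$ and $\omega(G)<\Delta(G)$, and Reed \cite{Reed99} proved this for large degrees. Reed \cite{Reed98} also conjectured that $\chi(G)\le\lceil(\Delta(G)+1+\omega(G))/2\rceil$, and proved it when $\Delta(G)$ is large and $\omega(G)/\Delta(G)$ is close to $1$.

An \emph{equitable $k$-coloring} is a proper $k$-coloring whose class sizes differ by at most one. The counterpart of the greedy bound is the Hajnal-Szemer\'edi Theorem \cite{HS}: every graph with $\Delta(G)<k$ has an equitable $k$-coloring. See \cite{KKMS} for an algorithm and \cite{DeB} for a recent short proof. The counterpart of Brooks' theorem was proposed in 1994.

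\begin{conj}[Chen, Lih and Wu \cite{CLW}]\label{conj:CLW}
Let $k\ge3$. A connected graph $G$ with $\Delta(G)\le k$ has an equitable $k$-coloring unless $G=K_{k+1}$, or $k$ is odd and $G=K_{k,k}$.
\end{conj}

Kierstead and Kostochka proved the conjecture for $k\le4$ \cite{KK12} and for $k\ge|G|/4$ \cite{KK15}; the survey \cite{KKX} lists further cases. Cheng, Li, Sun and Wang \cite{CLSW} proved it, together with an Ore-type strengthening conjectured in \cite{KK08}, when $k\ge c|G|$ for a fixed $c>0$ and $|G|$ is large. They asked what happens when $k=o(|G|)$. For fixed class size, Gan, Han and Hu \cite{GHH} studied the algorithmic problem when $\Delta(G)$ is slightly larger than $k$.

We treat graphs of every order, and we allow $\Delta(G)$ to be larger than $k$ by a linear amount. In this range new exceptional graphs appear, and they all belong to one family.

\begin{definition}
A \emph{$k$-obstruction} is a complete multipartite graph $K_{n_1,\dots,n_t}$ such that $t\ge2$, every $n_i$ is odd, and $\sum_{i=1}^t(n_i+1)/2=k+1$.
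\end{definition}

A $k$-obstruction has $2k+2-t\le 2k$ vertices, so the classes of an equitable $k$-coloring would have size at most two. But $k+1$ such classes are needed to cover it. Examples are $K_{k+1}$, and $K_{a,2k-a}$ for odd $a$.

\begin{theorem}\label{main}
There exist absolute constants $\eps>0$ and $k_0$ such that the following holds for every $k\ge k_0$. If $G$ is a graph with $\Delta(G)\le(1+\eps)k$ that contains no $k$-obstruction as a subgraph, then $G$ has an equitable $k$-coloring.
\end{theorem}

The theorem is false for $\eps=1/5$; see Section \ref{sec:remarks}. The next two corollaries are the equitable versions of the two theorems of Reed mentioned above. Here $\vee$ denotes the join.

\begin{corollary}\label{cor:BK}
Let $k\ge k_0$ and $\Delta(G)\le k+1$. Then $G$ has an equitable $k$-coloring unless it contains $K_{k+1}$, or $K_{k-1}\vee\overline{K_3}$, or $K_{k,k}$ with $k$ odd, or $K_{k-1,k+1}$ with $k$ even.
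\end{corollary}

\begin{corollary}\label{cor:Reed}
Let $k\ge k_0$, $\Delta(G)\le(1+\eps)k$ and $k\ge(\Delta(G)+\omega(G))/2$. Then $G$ has an equitable $k$-coloring unless it contains $K_{a,2k-a}$ for some odd $a$.
\end{corollary}

Corollary \ref{cor:Reed} is sharp for every value of $\Delta(G)$ between $k$ and $(1+\eps)k$. Indeed, the obstruction $K_{k-c}\vee\overline{K_{2c+1}}$ has $\Delta=k+c$ and $\Delta+\omega=2k+1$.

When $\Delta(G)\le k$, Corollary \ref{cor:BK} shows that Conjecture \ref{conj:CLW} holds for all $k\ge k_0$. Our method says nothing about $k<k_0$, and we have not computed $\eps$ or $k_0$.

\subsection{Reformulation of Theorem \ref{main}}

If $G$ contains a $k$-obstruction, then the subgraph induced on its vertices has no equitable $k$-coloring. So Theorem \ref{main} is a characterization. For $k\ge k_0$ and $\Delta(G)\le(1+\eps)k$, the following are equivalent:
\begin{itemize}
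\item every induced subgraph of $G$ has an equitable $k$-coloring;
\item every induced subgraph of $G$ on at most $2k$ vertices has an equitable $k$-coloring;
\item $G$ contains no $k$-obstruction.
\end{itemize}
In the complement, the theorem concerns clique factors. Let $F$ be a graph on $rk$ vertices with minimum degree at least $rk-1-(1+\eps)k$ and no $K_r$-factor. Then, for some $t\ge2$, there are $t$ disjoint odd sets of total size $2k+2-t$ with no edges of $F$ between them. The constants do not depend on $r$.

\subsection{Sketch of the proof of Theorem \ref{main}}

We first split $G$ into near-cliques of order about $k$ and a sparse remainder. Each near-clique $K$ has a matching of non-edges of size at least $|K|-k$, since there is no obstruction. We contract such pairs and add them to the remainder, obtaining a \emph{core} graph. A coloring of the core extends to $G$ provided no color class sends many edges to a single near-clique. If a contracted near-clique has fewer than $k$ vertices, then we may also prescribe the colors that it omits. Near-cliques, matchings of non-edges and the use of repeated colors in a random coloring come from Reed \cite{Reed98} and Molloy and Reed \cite{MRbook,MR14}. The new difficulty is to control the class sizes exactly. There are three cases.

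\medskip\noindent\textbf{The core is large.} We color it by a local random procedure, keep only the colors whose classes behave typically, and complete the coloring by a counting argument. We then correct the class sizes by transfers in which each class receives vertices from at most five others. This keeps the edges to the near-cliques spread out.

\medskip\noindent\textbf{The core is small and the near-cliques omit many colors.} The omitted colors can then absorb any imbalance of the core.

\medskip\noindent\textbf{The core is small and the near-cliques omit few colors.} Here we move a bounded number of near-cliques into the core. Since the harmonic series diverges, we can do so in such a way that the remaining near-cliques have very few outgoing edges compared with the reciprocal of the class size. A few extra edges in the core then force the required spread, and we apply the non-extremal theorem of \cite{CLSW}.

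\subsection{Organization}

Section \ref{sec:prelim} contains the tools and the deduction of the corollaries. In Section \ref{sec:main} we state four lemmas and prove Theorem \ref{main} from them. The two lemmas on sparse graphs are proved in Section \ref{sec:sparse}, and the two on near-cliques in Section \ref{sec:cliques}. Section \ref{sec:remarks} contains some remarks.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a graph $G$ we write $|G|$ for its order and $\overline G$ for its complement. We write $e(X)$ for the number of edges inside $X$, $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$, and $d(v,X)$ for the number of neighbors of $v$ in $X$. For a function $w$ on the vertices, $w(X)=\sum_{x\in X}w(x)$. Also $x^+=\max\{x,0\}$. The notation $\alpha\ll\alpha'$ means that $\alpha>0$ is sufficiently small in terms of $\alpha'$. Throughout,
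\[\beta:=1/100 .\]
A graph is \emph{$(\sigma,k)$-sparse} if every set of at most $k$ vertices spans at most $(\frac12-\sigma)k^2$ edges. We say \emph{$\sigma$-sparse} when $k$ is clear. For large $k$, such a graph has no clique of order at least $(1-\sigma/2)k$.

\subsection{Preliminaries}

\begin{fact}\label{fact:sparse}
Let $0<\delta\le1$. If $H-Z$ is $\sigma$-sparse and every vertex of $Z$ has degree at most $(1-\delta)k$ in $H$, then $H$ is $\sigma\delta/4$-sparse.
\end{fact}
\begin{proof}
Let $|X|\le k$ and $z=|X\cap Z|$. If $z\le\sigma k/2$, then $e(X)\le(\frac12-\sigma)k^2+zk\le(\frac12-\frac\sigma2)k^2$. Otherwise $2e(X)\le k^2-z\delta k\le(1-\sigma\delta/2)k^2$.
\end{proof}

The following is the minimum degree case of the non-extremal theorem of Cheng, Li, Sun and Wang, stated for the complement. Note that if $H$ is $\sigma$-sparse, then every $k$-set spans at least $\sigma k^2/2$ edges of $\overline H$.

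\begin{theorem}[{\cite[Theorem 3.1]{CLSW}}]\label{thm:CLSW}
For every integer $r\ge3$ and every $\sigma>0$ there is $\alpha>0$ such that the following holds for large $k$. Every $(\sigma,k)$-sparse graph on $rk$ vertices with maximum degree at most $(1+\alpha)k$ has an equitable $k$-coloring.
\end{theorem}

We use the inequalities of Chernoff, Hoeffding and McDiarmid freely. We also use the Efron-Stein inequality \cite[Theorem 3.1]{BLM}: if $X$ is a function of independent variables and $X^{(y)}$ is its value after the $y$-th variable is resampled, then $\operatorname{Var}X\le\frac12\sum_y\EE(X-X^{(y)})^2$.

\begin{lemma}[Negative association \cite{DR}]\label{lem:NA}
Place balls independently into bins. Let $Z_1,\dots,Z_g\in[0,B]$ be functions of the contents of pairwise disjoint sets of bins, either all increasing or all decreasing. Then $\PP(|\sum Z_i-\EE\sum Z_i|\ge s)\le2e^{-2s^2/(gB^2)}$.
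\end{lemma}

\begin{lemma}[Local Lemma, see \cite{HSS}]\label{lem:LLL}
Consider finitely many bad events determined by independent variables. Suppose that each has probability at most $p$ and shares variables with at most $D$ bad events, where $4pD\le1$. Then the event $\mathcal G$ that no bad event occurs has positive probability. Moreover, if an event $E$ shares variables with at most $D$ bad events, then $|\PP(E\mid\mathcal G)-\PP(E)|\le4pD$.
\end{lemma}

The last assertion follows by applying the bound $\PP(E\mid\mathcal G)\le(1-2p)^{-D}\PP(E)$ of \cite{HSS} to $E$ and to its complement. The next lemma is the Local Lemma for permutations, with each event given weight twice its probability.

\begin{lemma}[\cite{HaSr}, see also \cite{LS}]\label{lem:perm}
Let $\pi_i:F_i\to P_i$ be independent uniformly random bijections. Suppose that each bad event prescribes one or two values $\pi_i(u)=a$, and say that it then involves $(i,u)$ and $(i,a)$. If for each $(i,u)$ and each $(i,a)$ the bad events involving it have total probability at most $1/20$, then some outcome avoids all bad events.
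\end{lemma}

\subsection{Matchings and obstructions}

\begin{lemma}\label{lem:Tutte}
Let $H$ be a graph with $|H|\le2k$ that contains no $k$-obstruction. Then $\overline H$ has a matching of size $(|H|-k)^+$, and hence $H$ has an equitable $k$-coloring.
\end{lemma}
\begin{proof}
Let $\nu$ be the matching number of $\overline H$ and suppose that $|H|-\nu\ge k+1$. By the Tutte-Berge formula there is a set $U$ such that the orders $n_i$ of the components of $\overline H-U$ satisfy $\sum\lceil n_i/2\rceil=|H|-\nu$. These components are the parts of a complete multipartite subgraph of $H$. Delete one vertex from each even part, which does not change the sum. Deleting two vertices of one part, or a part of size one, lowers the sum by one, so we can make it exactly $k+1$. At least two parts remain since $|H|\le2k$, and we have found a $k$-obstruction.
\end{proof}

\begin{fact}\label{fact:obs}
Let $k\ge9$ and $0\le c\le k/4$. A $k$-obstruction of maximum degree at most $k+c$ is either $K_{a,2k-a}$ with $a$ odd, or has at least $k+1-c$ parts.
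\end{fact}
\begin{proof}
Suppose that there are $t\ge3$ parts, the smallest having size $n_1$. The maximum degree is $2k+2-t-n_1$, so $t+n_1\ge k+2-c$. If $n_1=1$ we are done. If $n_1\ge3$, then $(t-3)(n_1-2)\ge0$ and $t(n_1+1)\le2k+2$ give $t+n_1\le(2k+2)/3+2<k+2-c$, a contradiction.
\end{proof}

We may assume that $\eps\le1/4$ and $k_0\ge\max\{9,1/\eps\}$. Then Corollary \ref{cor:BK} follows from Theorem \ref{main} and Fact \ref{fact:obs} with $c=1$. Corollary \ref{cor:Reed} follows with $c=\Delta(G)-k$, because then $\omega(G)\le k-c$; if $c<0$, it follows from the Hajnal-Szemer\'edi Theorem.

\section{Proof of Theorem \ref{main}}\label{sec:main}

The first two lemmas color sparse graphs.

\begin{lemma}[Small sparse graphs]\label{lem:small}
Let $1/k\ll\eps\ll\sigma,1/r$. Let $H$ be a $\sigma$-sparse graph with $|H|\le rk$ and $\Delta(H)\le(1+\eps)k$. Then $H$ has an equitable $k$-coloring or contains $K_{a,2k-a}$ for some odd $a$.
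\end{lemma}

\begin{lemma}[Large sparse graphs]\label{lem:large}
Let $1/k\ll\eps\ll1/C\ll\gamma\ll\beta$ and $\delta=\gamma^{1/4}$. Let $H$ be a $\gamma^2$-sparse graph with $|H|\ge Ck$ and $\Delta(H)\le(1+\eps)k$. Let $w_1,\dots,w_\ell$ be nonnegative integer functions on $V(H)$ such that, for all $i$ and $x$,
\[w_i(x)\le3\delta k,\qquad w_i(V(H))\le\gamma k^2,\qquad \textstyle\sum_iw_i(x)\le2k.\]
Then $H$ has an equitable $k$-coloring in which every class $X$ satisfies $w_i(X)\le\beta k$ for all $i$.
\end{lemma}

The other two lemmas deal with near-cliques. They assume the following.
\begin{enumerate}[label=$(\dag)$]
\item\label{dag} $1/k\ll\eps\ll\gamma\ll\beta$, $\delta=\gamma^{1/4}$ and $\sigma=\beta\gamma/15$. The graph $G$ has vertex set $V$, satisfies $\Delta(G)\le(1+\eps)k$, and contains no $k$-obstruction.
\end{enumerate}

\begin{lemma}[Partition]\label{lem:partition}
Assume \ref{dag}. There are disjoint sets $Q_1,\dots,Q_t\subseteq V$, numbers $0<\sigma_1\le\dots\le\sigma_t<\sigma_{t+1}:=\sigma$, and matchings $M_i$ in $\overline G[Q_i]$ such that the following hold, where $R_\ell:=V\setminus(Q_1\cup\dots\cup Q_\ell)$ and $s_i:=k-|Q_i|+|M_i|$.
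\begin{enumerate}[label={\rm(A\arabic*)}]
\item\label{A1} $G[R_\ell]$ is $\sigma_{\ell+1}$-sparse for $0\le\ell\le t$.
\item\label{A2} $\big||Q_i|-k\big|\le\gamma k$ and $e(Q_i,V\setminus Q_i)\le7(\sigma_i+\eps)k^2/\beta\le\gamma k^2$.
\item\label{A3} Each vertex in $Q_i$ has at most $2\beta k$ neighbors outside $Q_i$. Each vertex outside $Q_i$ has at least $\beta k/2$ non-neighbors in $Q_i$.
\item\label{A4} $|M_i|\le3\gamma k$ and $(\sigma_i-2\eps)^+k\le s_i\le4\gamma k$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Core]\label{lem:core}
In the setting of Lemma \ref{lem:partition}, let $0\le\ell\le t$. There are a graph $H_\ell$, a set $Z\subseteq V(H_\ell)$ and nonnegative integer functions $w_1,\dots,w_\ell$ on $V(H_\ell)$ with the following properties.
\begin{enumerate}[label={\rm(B\arabic*)}]
\item\label{B1} $|H_\ell|=|R_\ell|+\sum_{i\le\ell}|M_i|$, and $H_\ell-Z$ is an induced subgraph of $G[R_\ell]$.
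\item\label{B2} $d_{H_\ell}(x)+\sum_iw_i(x)$ is at most $(1+\eps)k$ for all $x$, and at most $(1-\delta/3)k$ for $x\in Z$.
\item\label{B3} $w_i(x)\le3\delta k$ for all $x$, and $w_i(V(H_\ell))\le e(Q_i,V\setminus Q_i)$.
\item\label{B4} Let $X_1,\dots,X_k$ be the classes of a proper coloring of $H_\ell$ with $w_i(X_a)\le\beta k$ for all $i$ and $a$. Let $L_1,\dots,L_\ell\subseteq[k]$ satisfy $|L_i|=s_i$. Then $G$ has a proper $k$-coloring in which each color $a$ is used exactly $|X_a|+\ell-|\{i:a\in L_i\}|$ times.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Choose constants, with $C$ and $J$ integers, such that
\[1/k_0\ll\eps\ll1/J\ll1/C\ll\gamma\ll\beta ,\]
and let $\kappa=\beta^3/300$. We may assume that $\sum_{j=0}^{J}\kappa/(2C+4j)\ge C+1$. Apply Lemma \ref{lem:partition}.

Call a proper coloring of $H_\ell$ \emph{spread} if $w_i(X)\le\beta k$ for every $i$ and every class $X$. It suffices to find a spread equitable $k$-coloring of some $H_\ell$. Indeed, we may then choose $L_1,\dots,L_\ell$ in turn, letting $L_i$ consist of $s_i$ colors $a$ for which $|X_a|-|\{i'<i:a\in L_{i'}\}|$ is largest. These numbers always differ by at most one, so \ref{B4} gives an equitable coloring of $G$.

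By \ref{A1}, \ref{B1}, \ref{B2} and Fact \ref{fact:sparse}, the graph $H_t$ is $\sigma\delta/12$-sparse, and hence $\gamma^2$-sparse. By \ref{A2}, \ref{B2} and \ref{B3}, its weight functions satisfy the conditions of Lemma \ref{lem:large}. Put $S=\sum_{i\le t}s_i$.

\medskip\noindent\textbf{Case 1.} $|H_t|\ge Ck$.

\medskip Lemma \ref{lem:large} gives a spread equitable coloring of $H_t$.

\medskip\noindent\textbf{Case 2.} $|H_t|<Ck$ and $S\ge(C+1)k$.

\medskip Add isolated vertices of weight zero until there are $Ck$ vertices, apply Lemma \ref{lem:large}, and delete them again. This gives a spread coloring of $H_t$ with $0\le|X_a|\le C$ for all $a$. Choose integers $y_1,\dots,y_k$ that differ by at most one and have sum $|H_t|-S$, and put $d_a=|X_a|-y_a$. Then $\sum_ad_a=S$ and $|d_a-S/k|\le C+1$, so $0\le d_a\le2S/k$. Since $s_i\le k/2$, for every $j$ the sum of any $j$ of the numbers $d_a$ is at most
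\[S\min\{1,2j/k\}\le\sum_i\min\{s_i,j\}.\]
By the Gale-Ryser theorem \cite{Ryser}, there are sets $L_i$ of size $s_i$ such that each $a$ lies in exactly $d_a$ of them. Now \ref{B4} gives a coloring of $G$ with class sizes $y_a+t$, which is equitable.

\medskip\noindent\textbf{Case 3.} $|H_t|<Ck$ and $S<(C+1)k$.

\medskip Set $\sigma_i=0$ for $i\le0$. If $\sigma_{t-j}>\kappa/(C+2j)$ for all $0\le j\le J$, then \ref{A4} and the choice of $J$ give $S\ge(C+1)k$, a contradiction. So let $j\le J$ be least with $\sigma_{t-j}\le\kappa/(C+2j)$, and put $\ell=t-j\ge0$ and $r=C+2j$. By \ref{B1} and \ref{A2}, we have $|H_\ell|\le|H_t|+2jk\le rk$. By \ref{A1} and the minimality of $j$, the graph $G[R_\ell]$ is $\min\{\sigma,\kappa/r\}$-sparse. By \ref{A2} and \ref{B3},
\begin{equation}\label{eq:weight}
w_i(V(H_\ell))\le\frac{14\kappa k^2}{\beta r}\qquad\text{for all }i\le\ell .
\end{equation}

Let $\delta'=\beta/(3r)\le\delta$ and $h=\lfloor\delta'k/2\rfloor\ge\beta k/(7r)$. For each $i\le\ell$, list the vertices $x$ with $w_i(x)\ge\delta'k$ in decreasing order of $w_i$. Cut the list into consecutive groups of size $h$, the last of which may be smaller. Form $H'$ from $H_\ell$ by making every group a clique, and let $Z'$ be the union of $Z$ and all groups.

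A group for $i$ raises the degree of a member $x$ by at most $w_i(x)/2$. So \ref{B2} gives $\Delta(H')\le(1+\eps)k$, and shows that the vertices of $Z'$ have degree at most $(1-\delta'/3)k$ in $H'$. Moreover, $H'-Z'$ is an induced subgraph of $G[R_\ell]$. By Fact \ref{fact:sparse}, $H'$ is $\sigma'$-sparse for some $\sigma'>0$ that depends only on $\gamma$, $C$ and $J$. Every vertex of a copy of $K_{a,2k-a}$ in $H'$ has degree at least $(1-\eps)k$, so such a copy avoids $Z'$ and lies in $G$. Thus there is no such copy with $a$ odd, and Lemma \ref{lem:small} gives an equitable $k$-coloring of $H'$.

Let $X$ be one of its classes and fix $i\le\ell$. Then $|X|\le r$, and $X$ meets each group at most once. Every weight in a group other than the first is at most the average weight in the preceding group. Hence, by \ref{B3} and \eqref{eq:weight},
\[w_i(X)\le r\delta'k+3\delta k+\frac{w_i(V(H_\ell))}{h}\le\frac{\beta k}3+3\delta k+\frac{98\kappa k}{\beta^2}\le\beta k .\]
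So we have a spread equitable coloring of $H_\ell$.
\end{proof}

\section{Sparse graphs}\label{sec:sparse}

\subsection{Proof of Lemma \ref{lem:small}}

Choose $\tau$ with $\eps\ll\tau\ll\sigma,1/r$. Since $H$ has no clique of order $(1-3\tau)k$, Lemma \ref{lem:Tutte} and Fact \ref{fact:obs} give the following.
\begin{enumerate}[label=$(*)$]
\item\label{star} If $(1-\tau)k\le k'\le k$, then every subgraph of $H$ on at most $2k'$ vertices has an equitable $k'$-coloring or contains $K_{a,2k'-a}$ for some odd $a$.
\end{enumerate}
In particular we may assume that $|H|>2k$. Write $|H|=pk+j$ with $p\ge2$ and $0\le j<k$.

Suppose that $j\ge\tau k$. Add a disjoint clique of order $k-j$. The new graph is $\sigma\tau/4$-sparse by Fact \ref{fact:sparse} and has $(p+1)k$ vertices. Theorem \ref{thm:CLSW} gives it an equitable $k$-coloring, and deleting the clique leaves an equitable coloring of $H$.

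Now suppose that $j<\tau k$. We remove $j$ independent sets of size $p+1$ one at a time. To find the next one, choose $p-1$ pairwise non-adjacent remaining vertices greedily. They have at least $(1-\sigma/2)k$ remaining common non-neighbors. These do not form a clique, so two of them complete the set.

Let $H'$ be the graph that is left and let $k'=k-j$. Then $|H'|=pk'$, $\Delta(H')\le(1+3\tau)k'$, and $H'$ is $(\sigma/2,k')$-sparse. An equitable $k'$-coloring of $H'$ would finish the proof. If $p\ge3$, then Theorem \ref{thm:CLSW} provides one. So we may assume that $p=2$ and $j\ge1$. By \ref{star}, we may also assume that $V(H')$ is the disjoint union of two odd sets $A$ and $B$ that are completely joined.

Then $|A|,|B|\ge(1-3\tau)k$, and each vertex of $H'$ has at most $4\tau k$ neighbors on its own side. Let $\{x,y,z\}$ be one of the removed sets. The vertex $z$ has a non-neighbor $v$ in $H'$, say in $A$. Replace $\{x,y,z\}$ by $\{x,y\}$, $\{z,v\}$ and an independent triple inside $B$. An even number of vertices remains on each side, and by Dirac's theorem each side splits into non-adjacent pairs. We have partitioned $H$ into $j$ independent triples and $k-j$ independent pairs. \qed

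\subsection{Proof of Lemma \ref{lem:large}}

Let $V=V(H)$, $N=|H|$ and $m=N/k\ge C$. Put
\[\zeta=\gamma^3,\qquad\xi=\gamma^{20},\qquad\eta=\gamma^{50},\]
and choose integers $q$ and $T$ with $1/C\ll1/T\ll1/q\ll\gamma$.

We first replace the weights by sets. Let $\mathcal A$ be the indexed family of the nonempty sets among
\[A_{i,j}=\{x:2^{-j-1}k<w_i(x)\le2^{-j}k\}.\]
For $A=A_{i,j}\in\mathcal A$ we have $2^{-j}<6\delta$ and $|A|\le k^2$, and we define
\[f(A)=\big\lceil2^{j/2}+\gamma^{-1/2}|A|/k\big\rceil .\]
Each vertex $x$ lies in at most $2k$ sets of $\mathcal A$, and in at most $2^{j+2}$ of them with second index $j$. Since $2^{j/2}>\gamma^{-1/8}/3$ and $\gamma$ is small,
\begin{equation}\label{eq:sum}
\sum_{A\ni x}2^{-f(A)/10}\le\sum_{j:\,2^{-j}<6\delta}2^{j+2}\,2^{-2^{j/2}/10}\le\eta^2 .
\end{equation}
Also $\sum_j2^{-j}|A_{i,j}|\le2\gamma k$. So if a set $X$ satisfies $|X\cap A|\le7f(A)$ for all $A\in\mathcal A$, then
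\[w_i(X)\le14k\sum_{j:\,2^{-j}<6\delta}2^{-j/2}+14\gamma^{1/2}k\le\beta k .\]
It therefore suffices to find an equitable $k$-coloring in which each class has at most $7f(A)$ vertices in each $A\in\mathcal A$.

\medskip\noindent\textbf{Step 1. A random partial coloring.}

\medskip Let $g=\lceil(1+\xi)k/q\rceil$. Take $P=gq$ colors, divided into $g$ \emph{batches} of $q$ colors each. Every vertex independently makes the following independent uniform choices: a batch, whether to be \emph{active} or \emph{inactive}, a \emph{level} in $[T]$, a \emph{first color} in its batch, and an ordering of the colors of its batch. The first three choices of all the vertices form the \emph{layout}.

A \emph{batch neighbor} of $x$ is a neighbor with the same batch. If $x$ has level $s$, put $\varphi(x)=1-s/T$. Call $x$ \emph{void} if one of the following holds.
\begin{enumerate}[label={\rm(C\arabic*)}]
\item\label{C1} $\varphi(x)<\eta$.
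\item\label{C2} $x$ has more than $2q$ batch neighbors, or a batch neighbor of the same level.
\item\label{C3} More than $(1-\varphi(x)/4)q$ batch neighbors of $x$ are active or have smaller level than $x$.
\end{enumerate}
The expected number of batch neighbors is at most $q$. Given the level of $x$, the expected number counted in \ref{C3} is at most $(1-\varphi(x)/2)q$. By Chernoff's bound and the choice of $q$ and $T$, we get $\PP(x\text{ is void})\le3\eta$.

We color the non-void vertices in two phases. In the first phase, each non-void active vertex receives its first color, unless some active neighbor has the same first color. In the second phase, the other non-void vertices are treated in increasing order of level. Each receives the earliest color in its ordering that does not yet appear on its neighborhood. By \ref{C3}, at least $\varphi(x)q/4$ colors are available to $x$ at that time. The result is a proper partial coloring, which we call the \emph{raw coloring}. Let $X_a$ be its class of color $a$.

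Put $\lambda(x)=5/(\varphi(x)q)$ if $\varphi(x)\ge\eta$, and $\lambda(x)=0$ otherwise. Given the layout, a non-void vertex $x$ has first color $a$ with probability at most $1/q$. Given also all first colors and all earlier steps, it receives $a$ in the second phase with probability at most $4/(\varphi(x)q)$. Summing over the phase in which each vertex is colored, we obtain for every set $W$ of vertices
\begin{equation}\label{eq:spread}
\PP(W\subseteq X_a\mid\text{layout})\le\prod_{x\in W}\lambda(x).
\end{equation}

Call $x\in X_a$ \emph{trimmed} if $|X_a\cap A|>f(A)$ for some $A\in\mathcal A$ containing $x$. Let $R$ be the set of void or trimmed vertices. Thus
\begin{equation}\label{eq:trim}
|(X_a\setminus R)\cap A|\le f(A)\qquad\text{for all $a$ and all $A\in\mathcal A$}.
\end{equation}

\medskip\noindent\textbf{Step 2. Local properties.}

\begin{claim}\label{cl:R}
If $|B|\le2k$, then $\PP(|B\cap R|>30\eta k)\le e^{-\sqrt k}$.
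\end{claim}
\begin{proof}
Call $x$ \emph{crowded} if, for some $A\ni x$, the sum of $\lambda(y)$ over the other vertices $y\in A$ in the batch of $x$ exceeds $f(A)/10$. This sum has independent terms in $[0,1]$, and its mean is at most $5(1+\log(1/\eta))|A|/k\le f(A)/100$. So it exceeds $f(A)/10$ with probability at most $2^{-f(A)/10}$. By \eqref{eq:sum}, $x$ is void or crowded with probability at most $4\eta$.

Fix a layout in which $x$ is neither void nor crowded. By \eqref{eq:spread} and \eqref{eq:sum}, the conditional probability that $x$ is trimmed is at most
\[q\lambda(x)\sum_{A\ni x}\frac{(f(A)/10)^{f(A)}}{f(A)!}\le\frac5\eta\sum_{A\ni x}2^{-f(A)}\le5\eta .\]

Let $n_i$ be the number of vertices of $B$ in batch $i$. Among them let $Z_i$ be void or crowded, and let $Z_i'$ of the others be trimmed. Then
\[|B\cap R|\le\sum_i\min\{Z_i,4q\}+\sum_i\min\{Z'_i,4q\}+2\sum_i(n_i-4q)^+ .\]
View the vertices as balls and the triples (batch, activity, level) as bins. Then $Z_i$ is an increasing function of the contents of the bins of batch $i$. The first sum has mean at most $8\eta k$, and Lemma \ref{lem:NA} applies to it. Given the layout, the second sum has independent terms and mean at most $10\eta k$, and Hoeffding's inequality applies. Each $n_i$ is binomial with mean at most $2q$, so the third sum has mean at most $\eta k$, and McDiarmid's inequality applies. Each of the three sums therefore exceeds the stated bound on its mean by $\eta k$ with probability $e^{-\Omega(k)}$.
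\end{proof}

Let $\rho(v)$ be the number of colors that appear on at least two active neighbors of $v$ outside $R$.

\begin{claim}\label{cl:repeat}
For each vertex $v$ we have $\PP\big(d(v)-\rho(v)>(1-5\zeta)k\big)\le2e^{-\sqrt k}$.
\end{claim}
\begin{proof}
We may assume that $d(v)\ge(1-\gamma^2/2)k$. By sparseness, $N(v)$ contains at least $\gamma^2k^2/3$ non-adjacent pairs. Each first color is uniform on all $P$ colors, and $k\le P\le2k$.

Call a color a \emph{candidate} if it is the first color of exactly two active neighbors of $v$, and these two are non-adjacent. Each non-adjacent pair gives a candidate with probability at least $1/(16k)$. By McDiarmid's inequality, there are at least $\gamma^2k/100$ candidates with probability $1-e^{-\Omega(k)}$.

Condition on the choices of $N(v)$. A candidate $a$ \emph{survives} if no active vertex outside $N(v)$ with first color $a$ is adjacent to one of its two vertices. This has probability at least $(1-1/(2k))^{3k}\ge1/5$. It is a decreasing function of the set of active vertices outside $N(v)$ with first color $a$. By Lemma \ref{lem:NA}, at least $\gamma^2k/1000\ge7\zeta k$ candidates survive with probability $1-e^{-\Omega(k)}$.

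A surviving candidate is counted by $\rho(v)$ unless one of its two vertices lies in $R$. The claim follows from Claim \ref{cl:R} with $B=N(v)$.
\end{proof}

Split $V$, and each $A\in\mathcal A$, into the least possible number of sets of size at most $k$. Our bad events are the event of Claim \ref{cl:R} for each of these sets, and the event of Claim \ref{cl:repeat} for each vertex. The raw color of $x$ depends only on the choices made within distance $T+3$ of $x$. Whether $x$ is trimmed depends only on raw colors in the sets $A\ni x$. So Lemma \ref{lem:LLL} applies with $p=2e^{-\sqrt k}$ and $D=k^{O(T)}$. On the event $\mathcal G$ that no bad event occurs, for all $A\in\mathcal A$ and $v\in V$,
\begin{equation}\label{eq:good}
|R|\le60\eta N,\qquad|A\cap R|\le30\eta(|A|+k),\qquad d(v)-\rho(v)\le(1-5\zeta)k .
\end{equation}

\medskip\noindent\textbf{Step 3. Choosing $k$ of the colors.}

\medskip For colors $a,b$ in different batches, let $m_{ab}$ be the number of inactive vertices of $X_a$ with no neighbor in $X_b$. The procedure is invariant under permutations of the batches and of the colors within a batch. Hence
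\[(1-1.2\xi)m\le(1-3\eta)N/P\le\EE|X_a|\le m .\]
With probability at least $1/3$, a vertex $v$ is inactive and non-void and satisfies $d(v)-\rho(v)\le(1-5\zeta)k$. In that case at least $5\zeta k$ colors outside its batch are absent from its neighborhood. By symmetry,
\[\EE m_{ab}\ge\frac{5\zeta kN}{3P^2}\ge1.5\zeta m .\]

\begin{claim}\label{cl:var}
If $X$ is $|X_a|$ or $m_{ab}$, then $\PP(|X-\EE X|>\eta m\mid\mathcal G)\le\eta^3$.
\end{claim}
\begin{proof}
Resample the choices of one vertex $y$. Only the classes in the old and new batches of $y$ can change. Fix a batch $i$, and write $d_i(z)$ for the number of neighbors of $z$ other than $y$ in batch $i$.

Apart from $y$ and its neighbors in batch $i$, every vertex of that batch keeps its void status and its outcome in the first phase. Any further change is passed from a non-void vertex to a non-void batch neighbor colored later, so it travels at most $T$ steps. By \ref{C2}, the set $D_i$ of vertices that enter or leave a class of batch $i$, together with $y$, satisfies
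\[|D_i|\le(1+d_i(y))(2q+2)^{T+1}.\]

Let $a$ lie in batch $i$ and $b$ in batch $i'$. Then $X$ changes only if the old or new batch of $y$ is $i$ or $i'$, which has probability at most $4/g$. The change is at most $|D_i|+\sum_{z\in D_{i'}}d_i(z)$. The variables $d_i(y)$ and $d_{i'}(y)$ are binomial with mean at most $q$. Now condition on both choices of $y$, on the set of vertices in batch $i'$, and on their choices. This determines $D_{i'}$, and each $d_i(z)$ is then binomial with mean at most $2q$. By the Cauchy-Schwarz inequality, the mean square of the change is $O_{q,T}(1/g)$. The Efron-Stein inequality gives $\operatorname{Var}X=O_{q,T}(N/g)=O_{q,T}(m)$.

Finally, $X$ is a sum of $N$ indicators, each depending on the choices of $k^{O(T)}$ vertices. Expand $(X-\EE X)^2$ as a sum of $N^2$ bounded terms. By Lemma \ref{lem:LLL}, conditioning on $\mathcal G$ changes the expectation of each term by at most $k^{-3}$. So
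\[\EE\big[(X-\EE X)^2\mid\mathcal G\big]\le O_{q,T}(m)+m^2/k\le\eta^5m^2,\]
as $m\ge C$. The claim follows from Markov's inequality.
\end{proof}

Call a color $a$ \emph{typical} if $\big||X_a|-\EE|X_a|\big|\le\eta m$. Call an ordered pair $(a,b)$ \emph{typical} if $a$ and $b$ lie in different batches and $m_{ab}\ge\zeta m$. By Claim \ref{cl:var} and Markov's inequality, we may fix an outcome in $\mathcal G$ with at most $3\eta^3P$ atypical colors and at most $4\eta^3P^2$ atypical pairs.

At most $10\eta^2k$ colors occur in more than $\eta k$ atypical pairs. By \eqref{eq:good}, at most $120\eta k/\xi$ colors have $|X_a\cap R|>\xi m/2$. Since $P\ge(1+\xi)k$, we can choose $k$ colors $a$ such that
\begin{equation}\label{eq:kept}
(1-2\xi)m\le|X_a\setminus R|\le(1+\eta)m,\qquad|X_a\cap R|\le\xi m/2,
\end{equation}
and $a$ occurs in at most $\eta k$ atypical pairs. From now on we use only these $k$ colors. We keep color $a$ on $X_a\setminus R$, and let $U_0$ be the set of all other vertices. At most $2\xi k$ colors were discarded, so \eqref{eq:trim}--\eqref{eq:kept} give
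\begin{equation}\label{eq:U}
|U_0|\le2\xi N,\qquad|A\cap U_0|\le30\eta(|A|+k)+2\xi kf(A)\le3\xi kf(A).
\end{equation}
We shall never recolor an active vertex outside $U_0$. Hence, by \eqref{eq:good}, the following holds at all later times.
\begin{enumerate}[label=$(**)$]
\item\label{free} For every vertex $v$, at least $4\zeta k$ of the $k$ colors are absent from $N(v)$.
\end{enumerate}

\medskip\noindent\textbf{Step 4. Completing the coloring.}

\medskip We use the counting method of Rosenfeld \cite{Ros} and of Wanless and Wood \cite{WW}. For $U\subseteq U_0$, call a coloring of $U$ \emph{valid} if it extends the current coloring properly, and uses each color at most $\sqrt\xi m$ times on $U$ and at most $f(A)$ times on $U\cap A$ for each $A\in\mathcal A$. Let $\Phi(U)$ be the number of valid colorings. We show by induction on $|U|$ that
\[\Phi(U)\ge\zeta k\,\Phi(U-v)\qquad\text{for all }v\in U .\]

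In a valid coloring of $U-v$, at most $|U_0|/\lfloor\sqrt\xi m\rfloor\le\zeta k$ colors are used $\lfloor\sqrt\xi m\rfloor$ times. By \ref{free}, there are at least $3\zeta k\,\Phi(U-v)$ proper extensions to $v$ that avoid these colors. If such an extension is not valid, then for some $A\ni v$ there is a set $W\subseteq A\cap(U-v)$ of size $f(A)$ all of whose vertices have the color of $v$. The extension is determined by $W$, this color, and a valid coloring of $(U-v)\setminus W$. By induction, \eqref{eq:U} and \eqref{eq:sum}, the number of these extensions is at most
\[k\sum_{A\ni v}\binom{|A\cap U_0|}{f(A)}(\zeta k)^{-f(A)}\,\Phi(U-v)\le k\sum_{A\ni v}\Big(\frac{3e\xi}{\zeta}\Big)^{f(A)}\Phi(U-v)\le\eta^2k\,\Phi(U-v).\]
This proves the inequality. Since $\Phi(\emptyset)=1$, there is a valid coloring of $U_0$, and we fix one.

\medskip\noindent\textbf{Step 5. Balancing the classes.}

\medskip Give each color a target size $\lfloor m\rfloor$ or $\lceil m\rceil$, so that the targets sum to $N$. The \emph{error} of a color is its class size minus its target. The errors sum to zero, and each has absolute value at most $E:=\lceil2\sqrt\xi m\rceil$. So we can order the colors such that all partial sums of the errors have absolute value at most $E$.

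For each two consecutive colors in this order, we transfer from one class to the other a number of vertices equal to the absolute value of the partial sum, in the direction given by its sign. These $k-1$ transfers make all errors zero, and each color is an end of at most two of them.

A vertex of color $a$ is \emph{movable} if it is inactive, lies in $X_a\setminus R$, and has not yet been moved. Write $a\to b$ if $a\ne b$ and at least $E$ movable vertices of color $a$ currently have no neighbor of color $b$. To transfer $d\le E$ vertices from $a$ to $b$, we find an \emph{intermediate} color $c$ with $a\to c\to b$. We move $d$ such vertices from $c$ to $b$, and then $d$ such vertices from $a$ to $c$. The coloring stays proper. Among the possible intermediate colors we always take one that has been used least often.

\begin{claim}\label{cl:transfer}
All transfers can be made, and no color is intermediate more than three times.
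\end{claim}
\begin{proof}
Suppose that this has been true so far. Let $Y_b$ be the set of vertices that have received color $b$ in Steps 4 and 5. Then $|Y_b|\le\sqrt\xi m+5E\le16\sqrt\xi m$. By \eqref{eq:kept}, at most $\xi m/2+5E\le16\sqrt\xi m$ inactive vertices of any $X_a$ are not movable.

Call $(a,b)$ \emph{open} if it is typical and at most $\zeta m/2$ vertices of $X_a$ have a neighbor in $Y_b$. An open pair satisfies $a\to b$, since $\zeta m/2-16\sqrt\xi m\ge E$. For each $b$, the number of $a$ for which $(a,b)$ is not open is at most
\[\eta k+\frac{2k|Y_b|}{\zeta m/2}\le\gamma^6k .\]
Call $a$ \emph{poor} if $(a,b)$ fails to be open for more than $k/10$ colors $b$. There are at most $10\gamma^6k$ poor colors, and a poor color stays poor because the sets $Y_b$ only grow.

Consider the next transfer, from $a$ to $b$. If $a$ is not poor, then there are at least $0.8k$ possible intermediate colors. At most $k/2$ colors have been used twice or more, so we take one used at most once. Consequently, only transfers from poor colors can use a color for the third time, and at most $20\gamma^6k$ colors have been used three times.

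Now let $a$ be poor. Some pair $(a,a')$ is typical, so there are at least $\zeta m/2$ movable vertices of color $a$. By \ref{free} and averaging, there are at least $\zeta k$ colors $c\ne a$ each of which is absent from the neighborhoods of at least a $\zeta$-fraction of these vertices. As $\zeta^2m/2\ge E$, each such $c$ satisfies $a\to c$. Since $\zeta k>21\gamma^6k$, one of them has $(c,b)$ open and has been used at most twice.
\end{proof}

The final coloring is equitable. Each final class consists of vertices colored in Step 4 with its color, together with vertices from at most six of the sets $X_a\setminus R$. By \eqref{eq:trim} and validity, it has at most $7f(A)$ vertices in each $A\in\mathcal A$. This proves Lemma \ref{lem:large}. \qed

\section{Near-cliques}\label{sec:cliques}

\subsection{Proof of Lemma \ref{lem:partition}}

Suppose that $Q_1,\dots,Q_{i-1}$ have been chosen. If $G[R_{i-1}]$ is $\sigma$-sparse, stop and put $t=i-1$. Otherwise choose $X\subseteq R_{i-1}$ with $|X|\le k$ and $e(X)$ maximum. Write $e(X)=(\frac12-\sigma_i)k^2$, so that $0<\sigma_i<\sigma$, and put
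\[Q_i=\{v\in R_{i-1}:d(v,X)\ge(1-\beta)k\}.\]
The numbers $\sigma_i$ are nondecreasing, and \ref{A1} holds by construction.

Write $Q=Q_i$ and $\mu=\sigma_i+\eps\le2\sigma$. We have
\[|X|\ge(1-2\mu)k,\qquad\sum_{v\in X}(k-d(v,X))\le2\mu k^2,\qquad e(X,V\setminus X)\le2\mu k^2 .\]
Hence $|X\setminus Q|\le2\mu k/\beta$ and $|Q\setminus X|\le3\mu k$, so $|Q\triangle X|\le3\mu k/\beta\le\gamma k/2$. It follows that $\big||Q|-k\big|\le\gamma k$ and
\[e(Q,V\setminus Q)\le2\mu k^2+2k|Q\triangle X|\le7\mu k^2/\beta\le\gamma k^2,\]
which is \ref{A2}.

A vertex of $Q$ has at least $(1-\beta-\gamma)k$ neighbors in $Q$. So it has at most $2\beta k$ neighbors outside $Q$ and at most $2\beta k$ non-neighbors inside $Q$. A vertex of $R_{i-1}\setminus Q$ has at most $(1-\beta+\gamma)k$ neighbors in $Q$, and a vertex of an earlier $Q_j$ has at most $2\beta k$. This gives \ref{A3}.

Let $\nu$ be the matching number of $\overline G[Q]$. By Lemma \ref{lem:Tutte}, $\nu\ge|Q|-k$. Let $M_i$ be a matching in $\overline G[Q]$ of size $\min\{\nu,\lceil2\gamma k\rceil\}$. Then $|M_i|\le3\gamma k$ and $0\le s_i\le4\gamma k$. If $|M_i|<\nu$, then $s_i\ge\gamma k\ge\sigma_ik$, as required.

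So suppose that $|M_i|=\nu$. Every non-edge of $G[Q]$ meets $M_i$, so there are at most $4\beta k\nu$ non-edges. Comparing $X$ with a subset of $Q$ of size $\min\{k,|Q|\}$ gives
\[\sigma_ik\le(k-|Q|)^++4\beta\nu+1 .\]
If $|Q|\le k$, then $s_i\ge\sigma_ik-1$. If $|Q|>k$, then the average degree of $G[Q]$ shows that $|Q|-k\le\eps k+1+8\beta\nu$. Hence
\[s_i\ge(1-8\beta)\nu-\eps k-1\ge4\beta\nu-\eps k-1\ge\sigma_ik-\eps k-2 .\]
In both cases \ref{A4} holds. \qed

\subsection{Proof of Lemma \ref{lem:core}}

Throughout the proof, $i$ ranges over $[\ell]$. A \emph{base} is a single vertex of $R_\ell$ or a pair in one of the matchings $M_i$. A base not contained in $Q_i$ is \emph{heavy} for $Q_i$ if it sends at least $\delta k$ edges to $Q_i$. By \ref{A2}, at most $\delta^3k$ bases are heavy for $Q_i$. Each base is heavy for at most $2/\delta$ of the sets $Q_i$.

Whenever a base is heavy for $Q_i$, we give it a \emph{partner} in $Q_i$; similar identifications are used in \cite{MR14}. We require that the partner lies in no base and has not been used before, that it has at most $\delta^2k$ neighbors outside $Q_i$, and that it is not adjacent to the base or to the earlier partners of that base. By \ref{A3}, at least $\beta k/2$ vertices of $Q_i$ have no neighbor in the base. The other requirements exclude at most $(6\gamma+\delta^3+\delta^2+2\delta)k<\beta k/2$ vertices. So the partners can be chosen greedily.

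A \emph{unit} is a base together with its partners. The units are disjoint independent sets, and at most $3\gamma k+\delta^3k\le2\delta^3k$ of them meet any one $Q_i$. The vertices of $H_\ell$ are the units. Two units are adjacent if $G$ has an edge between them or if they meet a common $Q_i$. Let $Z$ be the set of units with more than one vertex. Then \ref{B1} holds.

If a unit $x$ meets $Q_i$, put $w_i(x)=0$. Otherwise let $w_i(x)$ be the number of edges from $x$ to the vertices of $Q_i$ that lie in no unit. In the second case the base of $x$ is not heavy for $Q_i$, so $w_i(x)\le\delta k+(2/\delta)\delta^2k=3\delta k$. This gives \ref{B3}.

For \ref{B2}, note that $d_{H_\ell}(x)+\sum_iw_i(x)$ is at most the number of edges of $G$ from $x$ to vertices outside the sets $Q_i$ that $x$ meets, plus $2\delta^3k$ for each set $Q_i$ that it meets. If the base of $x$ is a single vertex with $p\ge0$ partners, then this is at most
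\[(1+\eps)k-p(\delta-\delta^2-2\delta^3)k,\]
which is at most $(1-\delta/3)k$ when $p\ge1$. If the base is a pair, then by \ref{A3} it is at most $4\beta k+2\delta^3k+(2/\delta)(\delta^2+2\delta^3)k\le k/2$.

It remains to prove \ref{B4}. Give every vertex of a unit the color of that unit. This is a proper partial coloring of $G$, and the units meeting $Q_i$ have distinct colors. For each $i$ and each such unit whose color lies in $L_i$, uncolor one of its vertices in $Q_i$. Call these vertices \emph{released}.

Let $F_i$ be the set of uncolored vertices of $Q_i$. Let $P_i$ be the set of colors that are neither in $L_i$ nor on a unit meeting $Q_i$. If $Q_i$ contains $p_i$ partners and $r_i$ released vertices, then
\[|F_i|=|Q_i|-2|M_i|-p_i+r_i=k-s_i-|M_i|-p_i+r_i=|P_i|,\]
and this number is at least $k/2$.

Color the sets $F_i$ by independent uniformly random bijections $\pi_i:F_i\to P_i$. No conflict arises inside $Q_i$. There are two kinds of bad events:
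\begin{itemize}
\item $\pi_i(u)=a$, where $u$ has an already colored neighbor of color $a$ outside $Q_i$;
\item $\pi_i(u)=\pi_j(u')=a$, where $i\ne j$ and $uu'\in E(G)$.
\end{itemize}
By \ref{A3}, the events involving $(i,u)$ have total probability at most $2\beta k\cdot2/k=4\beta$. Now let $a\in P_i$. No unit of color $a$ meets $Q_i$, so at most $w_i(X_a)+r_i\le(\beta+2\delta^3)k$ vertices of $F_i$ have a neighbor already colored $a$. Together with \ref{A2}, this shows that the events involving $(i,a)$ have total probability at most
\[2(\beta+2\delta^3)+\gamma k^2\cdot4/k^2\le4\beta .\]
Since $4\beta\le1/20$, Lemma \ref{lem:perm} gives a proper coloring of $G$.

Finally we count. The number of vertices of color $a$ in $Q_i$ is one, plus one if a pair of $M_i$ had color $a$ in the coloring of $H_\ell$, minus one if $a\in L_i$. The number in $R_\ell$ is the number of units in $X_a$ whose base is a single vertex. So color $a$ is used $|X_a|+\ell-|\{i:a\in L_i\}|$ times. \qed

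\section{Concluding remarks}\label{sec:remarks}

\subsection{The range of the theorem}

Theorem \ref{main} cannot hold with $\eps=1/5$. Let $2k+1=5s$, and obtain $G$ from a $5$-cycle by replacing each vertex with a clique of order $s$ and each edge with a complete bipartite graph. Then $\Delta(G)=3s-1<6k/5$. Since $G$ has $2k+1$ vertices and no independent triple, it is not $k$-colorable. On the other hand, $\overline G$ has a Hamilton cycle, so $G-v$ has an equitable $k$-coloring for every vertex $v$. Hence $G$ contains no $k$-obstruction. We do not know whether every $\eps<1/5$ works for large $k$.

\subsection{Further research}

It is natural to ask whether the degree condition in Theorem \ref{main} can be replaced by the Ore-type condition that $d(x)+d(y)\le(2+\eps)k$ for every edge $xy$. This would extend the main theorem of \cite{CLSW} in the same way. The difficulty for our proof lies in Lemma \ref{lem:large}, where a vertex of degree well above $k$ need not satisfy \ref{free}.

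The degree sequence conjecture at the end of \cite{CLSW} also excludes every $k$-obstruction. It would be interesting to find one condition on the degrees, covering both that conjecture and Theorem \ref{main}, under which the $k$-obstructions are the only minimal graphs without an equitable $k$-coloring.

\end{document}
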